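\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=28mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\def\db{\mathsf{D^b}}
\def\D{\mathsf{D}}
\def\dqc{\mathsf{D_{qc}}}
\def\supp{\operatorname{\mathsf{Supp}}}
\def\spec{\operatorname{\mathsf{Spec}}}
\def\Ext{\mathsf{Ext}}
\def\End{\mathsf{End}}
\def\Hilb{\mathsf{Hilb}}
\def\Pic{\mathsf{Pic}}
\def\Nm{\mathsf{Nm}}
\def\HH{\mathsf{HH}}
\def\H{\mathsf{H}}
\def\ch{\operatorname{ch}}
\def\td{\operatorname{td}}
\def\dv{\operatorname{div}}
\def\id{\mathsf{id}}
\def\O{\mathcal{O}}
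\def\P{\mathcal{P}}
\def\QQ{\mathcal{Q}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}

\title[Derived equivalences and Calabi--Yau fibrations]{Derived equivalences of smooth projective varieties and reconstruction of Calabi--Yau fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two smooth complex projective varieties are called {\it derived equivalent} if their bounded derived categories of coherent sheaves are equivalent.
We prove that every such equivalence is, over a dense open subset of a common base, a family of equivalences between Calabi--Yau varieties, and that both canonical divisors come from one divisor on that base.
The base is reconstructed from the thick subcategories which are ideals for both tensor structures.
We deduce new cases of the derived invariance of Hodge numbers in every dimension.
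\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety, and let
$$
\db(X):=\db(\mathsf{coh}\,X)
$$
be its bounded derived category.
How much of $X$ is remembered by $\db(X)$ is a basic problem in birational geometry and mirror symmetry.
Two such varieties $X$ and $Y$ are called:
\begin{itemize}
\item {\it derived equivalent} if there is a $\C$-linear triangle equivalence $\db(X)\cong\db(Y)$,
\item {\it $K$-equivalent} if there are birational morphisms $\mu:W\to X$ and $\nu:W\to Y$ from a smooth projective variety with $\mu^*K_X\sim_\Q\nu^*K_Y$.
\end{itemize}
If $\pm K_X$ is ample, derived equivalence implies isomorphism \cite{BO}, and if $\pm K_X$ is big, it implies $K$-equivalence \cite{Kaw}.
In general it implies neither, even for birational $X$ and $Y$ \cite{Ueh04}.
The classical exceptions are Calabi--Yau varieties and fibrations by them.
Here and below, {\it Calabi--Yau} means smooth and projective with torsion canonical bundle; a point is allowed.
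This leads to the following question.

\begin{ques}\label{ques}
Is every derived equivalence generically a family of derived equivalences between Calabi--Yau varieties?
In particular, if $X$ has no rational fibration with Calabi--Yau fibers of positive dimension, is every variety derived equivalent to $X$ also $K$-equivalent to it?
\end{ques}

For surfaces this is the picture given by the classification of Bridgeland--Maciocia \cite{BM} and Kawamata \cite{Kaw}, and by Uehara's trichotomy \cite{Ueh19}.
In higher dimensions, the closest result we know is due to Toda \cite{Tod}.
He showed that derived equivalences respect the fibrations defined by $|\pm mK_X|$, and used this to study threefolds of positive Kodaira dimension.
Lieblich and Olsson \cite{LO} constructed relative kernels for the canonical and Albanese fibrations.
These works start from a fibration which is given in advance, and whose fibers need not be Calabi--Yau.

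We answer Question \ref{ques} affirmatively, with no assumption on the dimension or on the Kodaira dimension.

\begin{thm}[Theorems \ref{base} and \ref{fibers}]\label{main}
Let $\Phi:\db(X)\to\db(Y)$ be a derived equivalence with kernel $\P$.
Then there are morphisms of smooth projective varieties
$$
X\xleftarrow{\ \mu\ }X'\xrightarrow{\ f\ }B\xleftarrow{\ g\ }Y'\xrightarrow{\ \nu\ }Y
$$
with $\mu,\nu$ birational, a $\Q$-divisor $D$ on $B$, and a dense open subset $B^0\subseteq B$, with the following properties.
\begin{enumerate}[\rm(a)]
\item $\mu^*K_X\sim_\Q f^*D$ and $\nu^*K_Y\sim_\Q g^*D$.
\item $\mu$ and $\nu$ are open immersions on $X^0:=f^{-1}(B^0)$ and $Y^0:=g^{-1}(B^0)$.
Over $B^0$, the morphisms $f$ and $g$ are smooth with connected Calabi--Yau fibers $F_b$ and $G_b$.
\item $\P|_{X^0\times Y}$ is the direct image of a perfect complex $\QQ$ on $X^0\times_{B^0}Y^0$, and $\QQ$ induces an equivalence $\db(F_b)\cong\db(G_b)$ for every $b\in B^0$, as well as for the generic fibers.
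\end{enumerate}
\end{thm}

If the fibers are points, then (a) says that $X$ and $Y$ are $K$-equivalent.

The proof has a parallel in Matsui's support theory without tensor structure \cite{Mat}.
Matsui observed that an equivalence, although it ignores tensor products, preserves the lattice of thick subcategories.
When that lattice is classified by supports, he obtained a homeomorphism of the supporting spaces, and he then localized the equivalence at their points.
For a projective variety, supports classify only the thick tensor ideals, and $\Phi$ does not preserve these.
His viewpoint suggests considering the thick subcategories which are ideals for {\it both} tensor structures.
They define a common quotient space of $X$ and $Y$.
We show that this space is generically a variety, which is $B^0$, and then localize $\Phi$ at its points.
The other ingredients are Kawamata's comparison of canonical divisors on the support of a kernel \cite{Kaw} and the quotient construction of Campana \cite{Cam} (see also \cite[IV.4]{Kol96}).

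Theorem \ref{main} makes it possible to study derived invariants one fiber at a time.
It has been conjectured, following Kontsevich and Orlov \cite{Orl05}, that derived equivalent varieties have the same Hodge numbers.
This was proved in dimension at most three by Popa and Schnell \cite{PS}.
The numbers $h^{0,p}$ were treated in dimension four by Abuaf \cite{Abu}, and for varieties of maximal Albanese dimension by Caucci and Pareschi \cite{CP}.
We obtain the following result, in which powers of $c_1(X)$ are taken in $\H^*(X,\Q)$, and nonpositive powers mean $1$.

\begin{thm}[Corollary \ref{keq}, Theorems \ref{unit} and \ref{hodge}]\label{appl}
Let $X$ and $Y$ be derived equivalent of dimension $n$.
\begin{enumerate}[\rm(1)]
\item If $c_1(X)^n\neq0$, then $X$ and $Y$ are $K$-equivalent.
\item If $c_1(X)^{n-1}\neq0$, then $h^{p,q}(X)=h^{p,q}(Y)$ for all $p,q$, and there are dominant rational maps $X\dashrightarrow Y$ and $Y\dashrightarrow X$.
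\item If $c_1(X)^{n-4}\neq0$, then $h^{0,p}(X)=h^{0,p}(Y)$ for all $p$.
In particular, this holds for every fivefold which is not Calabi--Yau.
\end{enumerate}
Each hypothesis $c_1(X)^j\neq0$ may be replaced by $\kappa(X,K_X)\ge j$ or by $\kappa(X,-K_X)\ge j$.
\end{thm}

No positivity of $\pm K_X$ is required in (1)--(3).
We do not settle the conjecture on Hodge numbers in general; see Remark \ref{limits}.

The paper is arranged as follows.
Section 2 sets up the support theory for a pair of tensor structures.
In Section 3 we reconstruct the base $B$ and the divisor $D$.
In Section 4 we localize $\Phi$ over $B$, which completes the proof of Theorem \ref{main}.
Section 5 compares Hodge numbers.

Varieties are integral and defined over $\C$, points are closed points unless called generic, and functors between derived categories are derived.
We use repeatedly that an irreducible variety contained in a countable union of closed subsets is contained in one of them.

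\section{The support theory for a pair of tensor structures}

From now on we fix a derived equivalence $\Phi:\db(X)\to\db(Y)$.
By Orlov's theorem \cite{Orl97}, $\Phi$ and $\Phi^{-1}$ are Fourier--Mukai functors, with kernels $\P\in\db(X\times Y)$ and $\P'\in\db(Y\times X)$ which are mutually inverse for convolution.
Put $Z:=\supp\P$.

For a closed subset $R\subseteq X_1\times X_2$ and a subset $A\subseteq X_1$, let $R(A)$ be the set of $x_2$ with $(x_1,x_2)\in R$ for some $x_1\in A$.
We write $R^t$ for the transpose of $R$, and $\circ$ for composition of relations.
We begin by recalling some standard facts.

\begin{lem}[{\cite[Chapters 3--6]{Huy}}]\label{standard}
\begin{enumerate}[\rm(1)]
\item $\dim X=\dim Y=:n$ and $\supp\P'=Z^t$.
\item $\P\otimes\mathrm{pr}_X^*\omega_X\cong\P\otimes\mathrm{pr}_Y^*\omega_Y$.
\item $\supp\Phi(E)\subseteq Z(\supp E)$ for every $E\in\db(X)$.
\item $\supp\Phi(\O_x)=Z(x)$ for every $x\in X$, and this set is non-empty and connected.
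\end{enumerate}
\end{lem}

For a specialization-closed subset $W\subseteq X$, let $\db_W(X)$ consist of the objects supported in $W$.
By Thomason \cite[Theorem 3.15]{Tho}, these subcategories are exactly the thick tensor ideals of $\db(X)$.

\begin{dfn}
\begin{enumerate}[\rm(1)]
\item A closed subset $W\subseteq X$ is a {\it common support} if $\Phi(\db_W(X))$ is a tensor ideal of $\db(Y)$.
\item Put $R_m:=(Z^t\circ Z)^{\circ m}\subseteq X\times X$ for $m\ge1$.
The {\it class} of $x\in X$ is $[x]:=\bigcup_m R_m(x)$.
\end{enumerate}
Common supports and classes in $Y$ are defined in the same way, using $\Phi^{-1}$.
\end{dfn}

The $R_m$ form an increasing sequence of closed, symmetric and reflexive relations, so the classes partition $X$.
The assignment $[x]\mapsto Z([x])$ is a bijection from the classes in $X$ to those in $Y$.
The set $R_1(x)$ is the union of the connected sets $Z^t(y)$ with $y\in Z(x)$, all of which contain $x$.
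By induction, every $R_m(x)$ is connected.
Hence any two points of a class are joined by a chain of irreducible projective curves inside that class.

\begin{prop}\label{common}
A closed subset $W\subseteq X$ is a common support if and only if it is a union of classes.
In this case the following hold.
\begin{enumerate}[\rm(1)]
\item $Z(W)$ is a common support, and $\Phi(\db_W(X))=\db_{Z(W)}(Y)$.
\item Put $U=X\setminus W$ and $V=Y\setminus Z(W)$.
Then $\P|_{U\times V}$ and $\P'|_{V\times U}$ have supports proper over both factors, and they are mutually inverse for convolution.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $W$ is a common support, and write $\Phi(\db_W(X))=\db_{W'}(Y)$ by Thomason's theorem.
Applying Lemma \ref{standard}(4) to $\Phi$ and $\Phi^{-1}$ gives $Z(W)\subseteq W'$ and $Z^t(W')\subseteq W$.
So $R_1(W)\subseteq W$, and $W$ is a union of classes.

Conversely, if $W$ is a union of classes, then $Z^t(Z(W))=W$, and Lemma \ref{standard}(3) gives (1).
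Moreover
$$
Z\cap(U\times Y)=Z\cap(U\times V)=Z\cap(X\times V).
$$
Thus the restricted supports are proper over both factors, and restriction commutes with convolution by flat base change.
This proves (2).
\end{proof}

\begin{rem}
Give the set of classes the topology whose closed sets are the common supports.
Assign to an object the smallest common support containing its support.
This is a support data in the sense of \cite[\S2]{Mat}, and by Proposition \ref{common} the support data obtained from $X$ and from $Y$ are identified by $\Phi$.
In the situation of \cite[\S3]{Mat}, every thick subcategory is an ideal and the quotient is the whole space.
The class $[x]$ measures the failure of this for $\Phi$.
\end{rem}

Next we compare canonical divisors along the classes.

\begin{dfn}
Let $X_1,X_2$ be smooth projective varieties.
A closed subset $R\subseteq X_1\times X_2$ is {\it crepant} if $a_1^*K_{X_1}\sim_\Q a_2^*K_{X_2}$ for every morphism $(a_1,a_2):V\to X_1\times X_2$ from a normal projective variety with image in $R$.
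\end{dfn}

The first half of the following lemma is Kawamata's argument from \cite{Kaw}.

\begin{lem}\label{crepant}
The set $Z$ is crepant.
Transposes and compositions of crepant subsets are crepant.
In particular, $R_m$ and $Z\circ R_m$ are crepant for all $m$.
\end{lem}

\begin{proof}
Let $a=(a_1,a_2):V\to X\times Y$ have image in $Z$, and put $L=a_1^*\omega_X\otimes a_2^*\omega_Y^{-1}$.
The perfect complex $a^*\P$ has support $V$, so one of its cohomology sheaves $\mathcal H$ has rank $r>0$.
Lemma \ref{standard}(2) gives $\mathcal H\otimes L\cong\mathcal H$.
The sheaf $\mathcal H/\mathrm{torsion}$ is locally free outside codimension two.
Taking determinants there and using normality, we get $L^{\otimes r}\cong\O_V$.

The statement on transposes is clear.
Let $R\subseteq X_1\times X_2$ and $R'\subseteq X_2\times X_3$ be crepant, and let $(a_1,a_3):V\to R'\circ R$ be given.
The map $R\times_{X_2}R'\to R'\circ R$ is projective and surjective.
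So there is a generically finite surjection $h:V'\to V$ from a normal projective variety such that $(a_1h,a_3h)$ lifts to $R\times_{X_2}R'$.
Then $h^*(a_1^*K_{X_1}-a_3^*K_{X_3})\sim_\Q0$.
Pushing forward by $h$ finishes the proof.
\end{proof}

\section{Reconstruction of the common base}

A class is only known to be a countable union of closed sets.
In this section we show that general classes are the fibers of a proper morphism.
The next proposition is a form of Campana's quotient theorem \cite{Cam}, \cite[IV.4]{Kol96}.
We give a proof, because we also need control of the degenerate members of the family.

\begin{prop}\label{quotient}
There are a smooth projective variety $B$, a closed subvariety $\F\subseteq B\times X$ flat over $B$, a dense open subset $B^0\subseteq B$, and an integer $\ell$, with the following properties.
Write $\pi:\F\to B$ and $e:\F\to X$ for the projections, and put $F_b=e(\pi^{-1}(b))$.
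\begin{enumerate}[\rm(1)]
\item $e$ is birational, and is an open immersion on $\pi^{-1}(B^0)$.
\item $\pi$ is smooth with connected fibers over $B^0$, and $F_b$ is a class for every $b\in B^0$.
\item $F_b\times F_b\subseteq R_\ell$ for every $b\in B$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $d\ge0$ be the maximum of $\dim\Gamma-n$, where $\Gamma$ runs over the irreducible components of all the $R_m$ which dominate the first factor.
There is a subset $\Omega\subseteq X$, the complement of countably many proper closed subsets, such that $\dim R_m(x)\le d$ for all $m$ and all $x\in\Omega$.
Thus, for $x\in\Omega$, every closed subset of $X$ contained in $[x]$ has dimension at most $d$.

Choose a component $\Gamma$ of some $R_m$ attaining the maximum, and put $\ell=2m$.
Given $x\in\Omega$, take $z\in\Gamma(x)$ and an irreducible component $F$ of $\Gamma^t(z)$ through $x$.
Then $\dim F\ge\dim\Gamma-n=d$ and $F\times F\subseteq R_\ell$.
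Since $F\subseteq[x]$, we get $\dim F=d$.

Let $\mathcal S\subseteq\Hilb(X)$ be the set of $d$-dimensional subvarieties $F$ with $F\times F\subseteq R_\ell$.
Its Zariski closure has countably many irreducible components, and the members of $\mathcal S$ cover $\Omega$.
Hence the members of one component cover $X$.
Let $B$ be a resolution of this component, and let $\pi:\F\to B$ be the induced flat family.
Over a dense open subset $B^\circ\subseteq B$, the map to $\Hilb(X)$ is injective and the fibers of $\pi$ are integral.
By flatness, $\F$ and $\F\times_B\F$ are integral, and all fibers of $\pi$ have pure dimension $d$.
The fibers of $\F\times_B\F$ over a dense set of points map into $R_\ell$, so all of them do.
This proves (3).
In particular, a member $F_b$ which meets a class is contained in it.

\begin{claim}\label{c1}
If $x\in\Omega$ and $x\in F_b$, then $F_b=[x]$.
\end{claim}

Since $[x]$ is connected by chains of curves, it suffices to show that a member meeting an irreducible curve $C\subseteq[x]$ contains $C$.
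Put $T=\pi(e^{-1}(C))$.
The closed set $e(\pi^{-1}(T))$ lies in $[x]$, so it is a finite union of $d$-dimensional irreducible sets $A_1,\dots,A_s$.
Each $F_t$ with $t\in T$ is a union of some of the $A_i$.
The condition $A_i\subseteq F_t$ on $t\in T$ is closed.
It is also open, because it says that $F_t$ meets $A_i\setminus\bigcup_{j\ne i}A_j$, and $\pi^{-1}(T)\to T$ is flat.
So the set $F_t$ is constant on each connected component of $T$.

On the other hand, every connected component of $e^{-1}(C)$ maps onto $C$.
Indeed, let $\F\to\widetilde X\to X$ be the Stein factorization.
As $\widetilde X$ is integral and $X$ is normal, going-down shows that every irreducible component of the preimage of $C$ in $\widetilde X$ maps onto $C$; and $\F\to\widetilde X$ has connected fibers.
Now take $t\in T$ and a connected component of $e^{-1}(C)$ meeting $\pi^{-1}(t)$.
It lies over a single connected component of $T$, so $C\subseteq F_t$.
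This proves the claim.

By Claim \ref{c1}, a point of $\Omega$ lies on at most one member $F_b$ with $b\in B^\circ$.
Hence $e$ is birational.
By Zariski's main theorem, there is an open subset $U\subseteq X$ such that $e$ is an isomorphism over $U$, and all other fibers of $e$ are connected of positive dimension.

\begin{claim}\label{c2}
If $b\in B^\circ$ and $F_b$ meets $\Omega$, then $F_b\subseteq U$.
\end{claim}

Suppose that $z\in F_b\setminus U$.
Then $\pi(e^{-1}(z))$ is connected of positive dimension and contains $b$.
So it contains a point $b'\ne b$ of $B^\circ$.
The member $F_{b'}$ meets the class $F_b$, hence is contained in it.
Both are integral of dimension $d$, so they coincide.
This contradicts the injectivity of $B^\circ\to\Hilb(X)$, and the claim follows.

Thus $B^0:=B^\circ\setminus\pi(e^{-1}(X\setminus U))$ is a dense open subset, and (1) holds.
The set of $b\in B^0$ with $R_1(F_b)\not\subseteq F_b$ is constructible.
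By Claim \ref{c1}, it contains no $b$ for which $F_b$ meets $\Omega$, so it is not dense.
Removing its closure from $B^0$ and applying generic smoothness gives (2).
\end{proof}

Now we treat $X$ and $Y$ together.

\begin{thm}\label{base}
There are $X',Y',B,B^0,\mu,\nu,f,g$ and $D$ satisfying {\rm(a)} and {\rm(b)} of Theorem \ref{main}, such that $F_b$ and $G_b=Z(F_b)$ are classes for all $b\in B^0$.
\end{thm}

\begin{proof}
Apply Proposition \ref{quotient} to $\Phi$ and to $\Phi^{-1}$.
We get flat families $\F\to B$ and $\G\to C$, and open subsets $X^0\subseteq X$ and $Y^0\subseteq Y$ fibered in classes over $B^0$ and $C^0$.
The complements of $X^0$ and $Y^0$ are common supports.
Removing $Z^t(Y\setminus Y^0)$ from $X^0$ and $Z(X\setminus X^0)$ from $Y^0$, we may assume that $Z(X^0)=Y^0$.

The image of $Z\cap(X^0\times Y^0)$ in $B^0\times C^0$ is closed, and it projects bijectively onto both factors.
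So it defines a birational map $B\dashrightarrow C$.
We resolve this map, pull back both families, and shrink the open subsets.
Thus we may assume that $B=C$, $B^0=C^0$, and $G_b=Z(F_b)$ for $b\in B^0$.
For such $b$ we have $F_b\times G_b\subseteq Z\circ R_\ell$.
By flatness, the whole of $\F\times_B\G$ maps into $Z\circ R_\ell$.

Choose a closed point of the generic fiber of $\F\to B$, of degree $\delta$ say.
It defines a rational section of the relative Hilbert scheme of $\delta$ points.
After blowing up $B$ and shrinking $B^0$ once more, its closure $S\subseteq\F$ is finite and flat of degree $\delta$ over $B$.
Let $M$ be the pullback of $\omega_X$ to $S$, and let $D$ be a $\Q$-divisor such that $\delta D$ represents the norm $\Nm_{S/B}(M)$.

Let $X'\to\F$ and $Y'\to\G$ be resolutions which are isomorphisms over $B^0$.
This defines $\mu,\nu,f,g$.
The scheme $V=X'\times_BS$ is finite and flat of degree $\delta$ over $X'$.
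It is integral, since the generic fiber of $f$ is geometrically integral.
Its normalization maps to the crepant subset $R_\ell$, so on it $\mu^*\omega_X$ and $M$ agree up to torsion.
Push this relation forward to $X'$.
As norms commute with base change, we obtain
$$
\delta\,\mu^*K_X\sim_\Q c_1\bigl(f^*\Nm_{S/B}(M)\bigr)\sim\delta f^*D .
$$
The same argument for $S\times_BY'$, which maps to the crepant subset $Z\circ R_\ell$, gives $\nu^*K_Y\sim_\Q g^*D$ with the same $D$.
This is (a).
Restricting (a) to $F_b$ and $G_b$ and using adjunction, we see that their canonical bundles are torsion.
This gives (b).
\end{proof}

\begin{dfn}
The {\it Calabi--Yau dimension} of $\Phi$ is $d(\Phi):=n-\dim B$, the dimension of a general class.
\end{dfn}

Note that $d(\Phi)=d(\Phi^{-1})$.
We are free to shrink $B^0$, and to replace $B$, $X'$ and $Y'$ by higher models which are unchanged over $B^0$.

\section{Localization of derived equivalences}

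We keep the notation of Theorem \ref{base}, and shrink $B^0$ so that $B^0=\spec A$ is affine.
The kernel $\P^0:=\P|_{X^0\times Y^0}$ is supported on the fiber product set-theoretically.
We first show that it is a direct image from there.
The use of the vanishing of negative self-extensions for this purpose follows \cite{LO}.

\begin{lem}\label{descent}
Let $i:X^0\times_{B^0}Y^0\to X^0\times Y^0$ be the inclusion.
There is a perfect complex $\QQ$ with $i_*\QQ\cong\P^0$.
\end{lem}

\begin{proof}
By Proposition \ref{common}(2), convolution with $\P^0$ is an equivalence $\db(X^0\times X^0)\to\db(X^0\times Y^0)$.
It is linear over the functions on the first factor, and it sends $\O_\Delta$ to $\P^0$.
Hence $\Ext^{j}(\P^0,\P^0)=0$ for $j<0$, and the map
$$
A=\Gamma(X^0,\O)\to\End(\P^0),\qquad a\mapsto f^*a\cdot\id,
$$
is an isomorphism.
The function $f^*a-g^*a$ vanishes on $\supp\P^0$, so it acts nilpotently on $\P^0$.
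Since $A$ is reduced, it acts as zero.
Thus $\End(\P^0)\cong A$ as algebras over $T:=A\otimes_\C A$.

Choose a compact generator of $\dqc(X^0\times Y^0)$ \cite{BV}, and a K-flat dg $T$-algebra $\Lambda$ representing its derived endomorphism algebra.
The scheme $X^0\times Y^0$ is flat over $T$, and $i$ is the base change of $\spec A\to\spec T$.
As $i$ is affine, the generator pulls back to a compact generator, with derived endomorphism algebra $\Lambda\otimes_TA$.
So $i_*$ is identified with restriction of scalars $\D(\Lambda\otimes_TA)\to\D(\Lambda)$.

Represent $\P^0$ by a cofibrant dg $\Lambda$-module $P$, and let $\mathcal E$ be its endomorphism dg $T$-algebra.
Then $P$ is a dg module over $\Lambda\otimes_T\tau^{\le0}\mathcal E$.
By the first paragraph, $\tau^{\le0}\mathcal E\to\H^0(\mathcal E)=A$ is a quasi-isomorphism of dg $T$-algebras.
Hence $\Lambda\otimes_T\tau^{\le0}\mathcal E\to\Lambda\otimes_TA$ is a quasi-isomorphism, and $P$ is the restriction of an object $\QQ$ of $\D(\Lambda\otimes_TA)$.
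The complex $\QQ$ has bounded coherent cohomology because $i_*\QQ$ does.
It is perfect because the fiber product is smooth.
\end{proof}

The following theorem completes the proof of Theorem \ref{main}.

\begin{thm}\label{fibers}
The complex $\QQ$ induces equivalences $\Phi_b:\db(F_b)\to\db(G_b)$ for all $b\in B^0$, and a $\C(B)$-linear equivalence between the derived categories of the generic fibers of $f$ and $g$.
\end{thm}

\begin{proof}
Let $\QQ'$ be obtained from $\P'$ by Lemma \ref{descent}.
The two fiber products meet transversally in $X^0\times Y^0\times X^0$.
So the convolution of $\QQ$ and $\QQ'$ relative to $B^0$ is a complex on $X^0\times_{B^0}X^0$ whose direct image in $X^0\times X^0$ is the absolute convolution.
By Proposition \ref{common}(2), this direct image is $\O_\Delta$.
Direct image along a closed immersion is exact and fully faithful on sheaves.
Hence the relative convolution is itself $\O_\Delta$.
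The same holds in the other order.
Since $f$ and $g$ are smooth and proper over $B^0$, both isomorphisms survive base change to any point of $B^0$, closed or generic.
\end{proof}

The Calabi--Yau dimension is bounded by invariants of $X$ alone.

\begin{cor}\label{bound}
Put $d=d(\Phi)$.
Then $c_1(X)^{j}=0$ in $\H^*(X,\Q)$ for $j>n-d$, and $\kappa(X,\pm K_X)\le n-d$.
\end{cor}

\begin{proof}
We have $\mu^*K_X\sim_\Q f^*D$ and $\dim B=n-d$.
The first statement follows because $\mu^*$ is injective on rational cohomology.
The second follows because $\H^0(X,\pm mK_X)\cong\H^0(B,\pm mD)$ for sufficiently divisible $m$.
\end{proof}

\begin{cor}\label{keq}
The varieties $X$ and $Y$ are $K$-equivalent in each of the following cases:
\begin{enumerate}[\rm(1)]
\item no dense open subset of $X$ has a smooth projective morphism with Calabi--Yau fibers of positive dimension;
\item $c_1(X)^n\ne0$;
\item $\kappa(X,K_X)=n$ or $\kappa(X,-K_X)=n$.
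\end{enumerate}
\end{cor}

\begin{proof}
In each case $d(\Phi)=0$, by Theorem \ref{main}(b) or Corollary \ref{bound}.
Then $f$ and $g$ are birational.
By Theorem \ref{main}(a), the divisors $K_X$ and $K_Y$ agree on a common resolution of $X'$ and $Y'$ over $B$.
\end{proof}

Case (3) is Kawamata's theorem \cite{Kaw}, which is recovered here.

\begin{ex}
\begin{enumerate}[\rm(1)]
\item Let $J$ be an abelian variety of dimension $d$.
The Poincar\'e bundle gives an equivalence $\db(J\times\mathbb P^{n-d})\cong\db(\widehat J\times\mathbb P^{n-d})$.
Its classes are the fibers over $\mathbb P^{n-d}$.
So every value $0\le d\le n$ occurs, and the bounds on $c_1(X)^j$ and $\kappa(X,-K_X)$ in Corollary \ref{bound} are attained.
\item Uehara \cite{Ueh04} found derived equivalent rational elliptic surfaces which are not $K$-equivalent.
Theorem \ref{main} shows that every pair of derived equivalent varieties which are not $K$-equivalent has the same origin: both are fibered in Calabi--Yau varieties of positive dimension over one base.
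\end{enumerate}
\end{ex}

\section{Comparison of Hodge numbers}

In this section we prove the remaining parts of Theorem \ref{appl}.
By Corollary \ref{bound}, the hypotheses in (2) and (3) imply $d(\Phi)\le1$ and $d(\Phi)\le4$, respectively.
We put $d=d(\Phi)$, and arrange that $B\setminus B^0$ is a simple normal crossing divisor.

We start with the numbers $h^{0,p}$.
Fix $b\in B^0$, and write $F=F_b$, $G=G_b$ and $\Psi=\Phi_b$.
Let $v(E)=\ch(E)\sqrt{\td}$ be the Mukai vector, and let $\Psi^H:\H^*(F,\Q)\to\H^*(G,\Q)$ be the cohomological transform, which is an isomorphism.
It commutes with the monodromy action of $\pi_1(B^0,b)$, because $\QQ$ is defined on the whole family.
The next lemma is a monodromy invariant version of an argument of Abuaf \cite{Abu}.

\begin{lem}\label{rank}
If $d\le4$, there is a line bundle $L$ on $F$ such that $c_1(L)\in\H^2(F,\Q)$ is monodromy invariant and $\Psi(L)$ has nonzero rank.
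\end{lem}

\begin{proof}
We may assume that $d>0$.
Let $N$ be the space of invariant classes in $\mathsf{NS}(F)_\Q$.
It contains an ample class $h$.
Take $y\in G$, put $E=\Psi^{-1}(\O_y)$, and write $\ch(E)\td(F)=\sum u_i$ with $u_i\in\H^{2i}(F,\Q)$.
The $u_i$ are invariant Hodge classes, not all zero.
The rank of $\Psi(L)$ equals $\chi(L,E)=\int e^{-c_1(L)}\sum u_i$.

Suppose that this vanishes whenever $c_1(L)\in N$.
Separating degrees and polarizing, we get
\begin{equation}\label{orth}
\xi_1\cdots\xi_{d-i}\,u_i=0\qquad\text{for all }\xi_1,\dots,\xi_{d-i}\in N .
\end{equation}
In particular $u_0=u_d=0$, which is a contradiction if $d=1$.
Let $d\ge2$.
By the Hodge index theorem, the form $(\xi,\xi')\mapsto h^{d-2}\xi\xi'$ is nondegenerate on $N$.
Since $u_1\in N$, \eqref{orth} gives $u_1=0$.
By the hard Lefschetz and Lefschetz $(1,1)$ theorems, every invariant Hodge class of degree $2d-2$ lies in $h^{d-2}N$.
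So such a class is zero if it is orthogonal to $N$, and $u_{d-1}=0$.

This leaves only $d=4$ and $u_2\ne0$.
Then $hu_2$ is orthogonal to $N$, so $u_2$ is primitive.
The Hodge--Riemann relations give $\chi(E,E)=\int u_2^2>0$.
But $\chi(E,E)=\chi(\O_y,\O_y)=0$, a contradiction.
\end{proof}

We need two published results.

First, for an object $E$ on a smooth projective variety $F$, there is a trace map from $\Ext^j(E,E)$ to the Hochschild homology $\HH_{-j}(F)$, compatible with Fourier--Mukai functors \cite{CW}.
Identify $\HH_*(F)$ with $\H^*(F,\C)$ by the Hochschild--Kostant--Rosenberg isomorphism twisted by $\sqrt{\td}$.
Then the trace of $\alpha\otimes\id_E$ is $\alpha\cdot v(E)$ for $\alpha\in\H^j(F,\O_F)$ \cite{Cal,BF}, and $\Psi$ acts on Hochschild homology as $\Psi^H$ \cite[Theorem 1.2]{MS}.
Consequently, for $\alpha\in\H^j(F,\O_F)$ and $\beta\in\H^j(G,\O_G)$,
\begin{equation}\label{trace}
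\Psi(\alpha\otimes\id_E)=\beta\otimes\id_{\Psi(E)}\quad\Longrightarrow\quad\Psi^H(\alpha\cdot v(E))=\beta\cdot v(\Psi(E)).
\end{equation}

Second, let $f:X'\to B$ be a surjective morphism of smooth projective varieties, smooth outside a normal crossing divisor of $B$.
Koll\'ar \cite[Theorems 2.6 and 3.1]{Kol86} proved that $R^jf_*\O_{X'}$ is the lower canonical extension of the Hodge bundle $\mathrm{Gr}^0_F$ of the variation of Hodge structure $R^jf_*\Q$.
He also proved that $Rf_*\omega_{X'}$ is the direct sum of its shifted cohomology sheaves, which are locally free.
By duality, the same splitting holds for $Rf_*\O_{X'}$.

\begin{thm}\label{unit}
If $d(\Phi)\le4$, then $h^{0,p}(X)=h^{0,p}(Y)$ for all $p$.
\end{thm}

\begin{proof}
Choose $L$ as in Lemma \ref{rank}, and let $r\neq0$ be the rank of $\Psi(L)$.
Define $\theta_j:\H^j(F,\Q)\to\H^j(G,\Q)$ by sending $\alpha$ to the component of degree $j$ of $\Psi^H(\alpha\cdot v(L))$.
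This map is given by monodromy invariant Hodge classes.
So it is the fiber at $b$ of a morphism $R^jf_*\Q\to R^jg_*\Q$ of polarizable variations of Hodge structure on $B^0$.

Let $\beta\in\H^j(G,\O_G)$.
Since $\Psi$ is an equivalence and $\Ext^j(L,L)=\H^j(F,\O_F)$, there is $\alpha\in\H^j(F,\O_F)$ with $\Psi(\alpha\otimes\id_L)=\beta\otimes\id_{\Psi(L)}$.
By \eqref{trace}, $\theta_j(\alpha)=r\beta$.
Hence $\theta_j$ is surjective on the $(0,j)$-parts, that is, its cokernel has $\mathrm{Gr}^0_F=0$.

Polarizable variations of Hodge structure form a semisimple category.
So the image of $\theta_j$ is a direct summand of both variations.
By Koll\'ar's theorem, $R^jg_*\O_{Y'}$ is therefore a direct summand of $R^jf_*\O_{X'}$, and
$$
h^{0,p}(Y)=\sum_jh^{p-j}(B,R^jg_*\O_{Y'})\le\sum_jh^{p-j}(B,R^jf_*\O_{X'})=h^{0,p}(X).
$$
Applying this to $\Phi^{-1}$ gives the reverse inequality.
\end{proof}

We now turn to all Hodge numbers, and assume that $d\le1$.
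If $d=1$, the generic fibers $X_\eta$ and $Y_\eta$ are derived equivalent curves of genus one over $\C(B)$.
By Antieau--Krashen--Ward \cite{AKW}, two such curves satisfy $Y_\eta\cong\Pic^a(X_\eta)$ for some integer $a>0$, and likewise with the roles exchanged.
After shrinking $B^0$, we thus have $Y^0\cong\Pic^a(X^0/B^0)$, an \'etale $B^0$-morphism
$$
\psi:X^0\to Y^0,\qquad x\mapsto\O(a\cdot x),
$$
and a dominant $B^0$-morphism $Y^0\to X^0$.
If $d=0$, let $a=1$ and let $\psi$ be the isomorphism $X^0\cong B^0\cong Y^0$.

Choose $m>0$ such that $mD$ is integral, $m\mu^*K_X\sim f^*(mD)$ and $m\nu^*K_Y\sim g^*(mD)$.
Then there is a rational $m$-canonical form $\sigma$ on $Y$ with $\nu^*\dv_Y(\sigma)=g^*(mD)$.

\begin{lem}\label{form}
We have $\mu^*\dv_X(\psi^*\sigma)=f^*(mD)$.
\end{lem}

\begin{proof}
Replacing $X'$ by a higher model, we may assume that $\psi$ extends to a morphism $\psi':X'\to Y'$ over $B$.
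Let $R\ge0$ be the ramification divisor of $\nu\psi':X'\to Y$.
Then $\dv_{X'}(\psi^*\sigma)=f^*(mD)+mR$, and so
$$
\dv_X(\psi^*\sigma)=\mu_*f^*(mD)+m\mu_*R .
$$
The left side and the first term on the right are both linearly equivalent to $mK_X$.
Hence the effective divisor $\mu_*R$ is zero.
It follows that $\mu^*\dv_X(\psi^*\sigma)-f^*(mD)$ is the divisor of a rational function which has neither zeros nor poles on $X$.
Such a function is constant.
\end{proof}

The following proof uses $p$-adic integration as in Batyrev \cite{Bat} and Ito \cite{Ito}.
Integration along the fibers of dual fibrations goes back to Groechenig--Wyss--Ziegler \cite{GWZ}.
We shall use Katz's theorem \cite{Kat}: if two smooth projective varieties have models over a finitely generated subring $\Lambda\subseteq\C$ with equal numbers of points along every homomorphism from $\Lambda$ to a finite field, then they have the same Hodge numbers.

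\begin{thm}\label{hodge}
If $d(\Phi)\le1$, then $h^{p,q}(X)=h^{p,q}(Y)$ for all $p,q$, and there are dominant rational maps $X\dashrightarrow Y$ and $Y\dashrightarrow X$.
\end{thm}

\begin{proof}
The rational maps were constructed above.
Shrink $B^0$ so that it avoids $D$, and so that $\omega_{B^0}$ and $g_*\omega_{Y^0/B^0}$ have generators $\eta$ and $\varphi$.
Then $\sigma=g^*(u)\,(\eta\wedge\varphi)^{\otimes m}$ for a unit $u$ on $B^0$.

Spread everything out over a finitely generated subring $\Lambda\subseteq\C$ which is smooth over $\Z$ and contains $1/a$.
We may assume that $X,Y,X',Y',B$ are smooth and projective over $\Lambda$, and that $X^0,Y^0,B^0$ are fiberwise dense.
We may also assume that all the morphisms, isomorphisms and equalities of divisors above hold over $\Lambda$.
A homomorphism $\Lambda\to\mathbb F_q$ lifts to the ring of Witt vectors $W=W(\mathbb F_q)$.
Let $K$ be the fraction field of $W$.

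A point $b\in B^0(K)$ extends to a point of $B(W)$.
Let $\rho(b)$ be the absolute value at $b$ of a local equation of $mD$ near that point.
The canonical measure on $X(K)=X(W)$ has total mass $q^{-n}\#X(\mathbb F_q)$, and the complement of $X^0(K)$ has measure zero.
On $X^0(K)$ this measure equals $(\rho\circ f)^{-1/m}|\psi^*\sigma|^{1/m}$, by Lemma \ref{form}.
Similarly, the canonical measure on $Y^0(K)$ is $(\rho\circ g)^{-1/m}|\sigma|^{1/m}$.
Fubini's theorem gives
\begin{align*}
q^{-n}\#X(\mathbb F_q)&=\int_{B^0(K)}\Bigl(\frac{|u(b)|}{\rho(b)}\Bigr)^{1/m}\Bigl(\int_{F_b(K)}|\psi^*\varphi|\Bigr)|\eta|,\\
q^{-n}\#Y(\mathbb F_q)&=\int_{B^0(K)}\Bigl(\frac{|u(b)|}{\rho(b)}\Bigr)^{1/m}\Bigl(\int_{G_b(K)}|\varphi|\Bigr)|\eta|.
\end{align*}

We claim that the inner integrals agree.
This is clear if $d=0$, so let $d=1$.
There are morphisms between $F_b$ and $G_b$ in both directions, so one has a $K$-point if and only if the other does.
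If neither does, both integrals vanish.
Otherwise, a point $x\in F_b(K)$ and its image $\psi(x)$ identify both curves with the Jacobian of $F_b$, and $\psi$ with multiplication by $a$.
Under these identifications $\psi^*\varphi=a\varphi$, and $|a|=1$.
This proves the claim.

Hence $\#X(\mathbb F_q)=\#Y(\mathbb F_q)$, and Katz's theorem applies.
\end{proof}

\begin{cor}
Let $X$ and $Y$ be derived equivalent of dimension $n$, with $c_1(X)^{n-1}\ne0$.
Then $X$ is rationally connected (resp.\ unirational) if and only if $Y$ is.
\end{cor}

\begin{proof}
Both properties pass to the target of a dominant rational map.
\end{proof}

\begin{rem}\label{limits}
Theorem \ref{main} holds for every derived equivalence, but the results of this section depend on the dimension of the fibers.
The bound $d\le4$ enters Theorem \ref{unit} only through Lemma \ref{rank}.
So the numbers $h^{0,p}$ are derived invariants of all smooth projective varieties, provided that the conclusion of that lemma holds for Calabi--Yau fibers of every dimension.
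We have not proved this, and we have no result on $h^{p,q}$ with $p,q>0$ when $d\ge2$.
\end{rem}

\begin{thebibliography}{99}
\bibitem{Abu} R. Abuaf, Homological units, {\it Int. Math. Res. Not.} (2017), 6943--6960.
\bibitem{AKW} B. Antieau, D. Krashen and M. Ward, Derived categories of torsors for abelian schemes, {\it Adv. Math.} {\bf 306} (2017), 1--23.
\bibitem{Bat} V. Batyrev, Birational Calabi--Yau $n$-folds have equal Betti numbers, in {\it New trends in algebraic geometry}, Cambridge Univ. Press, 1999, 1--11.
\bibitem{BO} A. Bondal and D. Orlov, Reconstruction of a variety from the derived category and groups of autoequivalences, {\it Compositio Math.} {\bf 125} (2001), 327--344.
\bibitem{BV} A. Bondal and M. Van den Bergh, Generators and representability of functors in commutative and noncommutative geometry, {\it Mosc. Math. J.} {\bf 3} (2003), 1--36.
\bibitem{BM} T. Bridgeland and A. Maciocia, Complex surfaces with equivalent derived categories, {\it Math. Z.} {\bf 236} (2001), 677--697.
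\bibitem{BF} R.-O. Buchweitz and H. Flenner, The global decomposition theorem for Hochschild (co-)homology of singular spaces via the Atiyah--Chern character, {\it Adv. Math.} {\bf 217} (2008), 243--281.
\bibitem{Cal} A. C\u{a}ld\u{a}raru, The Mukai pairing II: the Hochschild--Kostant--Rosenberg isomorphism, {\it Adv. Math.} {\bf 194} (2005), 34--66.
\bibitem{CW} A. C\u{a}ld\u{a}raru and S. Willerton, The Mukai pairing I: a categorical approach, {\it New York J. Math.} {\bf 16} (2010), 61--98.
\bibitem{Cam} F. Campana, Cor\'eduction alg\'ebrique d'un espace analytique faiblement k\"ahl\'erien compact, {\it Invent. Math.} {\bf 63} (1981), 187--223.
\bibitem{CP} F. Caucci and G. Pareschi, Derived invariants arising from the Albanese map, {\it Algebr. Geom.} {\bf 6} (2019), 730--746.
\bibitem{GWZ} M. Groechenig, D. Wyss and P. Ziegler, Mirror symmetry for moduli spaces of Higgs bundles via $p$-adic integration, {\it Invent. Math.} {\bf 221} (2020), 505--596.
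\bibitem{Huy} D. Huybrechts, {\it Fourier--Mukai transforms in algebraic geometry}, Oxford Univ. Press, 2006.
\bibitem{Ito} T. Ito, Birational smooth minimal models have equal Hodge numbers in all dimensions, in {\it Calabi--Yau varieties and mirror symmetry}, Fields Inst. Commun. {\bf 38}, 2003, 183--194.
\bibitem{Kat} N. Katz, E-polynomials, zeta-equivalence, and polynomial-count varieties, appendix to T. Hausel and F. Rodriguez-Villegas, Mixed Hodge polynomials of character varieties, {\it Invent. Math.} {\bf 174} (2008), 555--624.
\bibitem{Kaw} Y. Kawamata, $D$-equivalence and $K$-equivalence, {\it J. Differential Geom.} {\bf 61} (2002), 147--171.
\bibitem{Kol86} J. Koll\'ar, Higher direct images of dualizing sheaves II, {\it Ann. of Math.} {\bf 124} (1986), 171--202.
\bibitem{Kol96} J. Koll\'ar, {\it Rational curves on algebraic varieties}, Springer, 1996.
\bibitem{LO} M. Lieblich and M. Olsson, Derived equivalences over base schemes and support of complexes, preprint, 2022.
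\bibitem{MS} E. Macr\`i and P. Stellari, Infinitesimal derived Torelli theorem for K3 surfaces, {\it Int. Math. Res. Not.} (2009), 3190--3220.
\bibitem{Mat} H. Matsui, Singular equivalences of commutative noetherian rings and reconstruction of singular loci, {\it J. Algebra} {\bf 522} (2019), 170--194.
\bibitem{Orl97} D. Orlov, Equivalences of derived categories and K3 surfaces, {\it J. Math. Sci.} {\bf 84} (1997), 1361--1381.
\bibitem{Orl05} D. Orlov, Derived categories of coherent sheaves and motives, {\it Russian Math. Surveys} {\bf 60} (2005), 1242--1244.
\bibitem{PS} M. Popa and C. Schnell, Derived invariance of the number of holomorphic $1$-forms and vector fields, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 44} (2011), 527--536.
\bibitem{Tho} R. W. Thomason, The classification of triangulated subcategories, {\it Compositio Math.} {\bf 105} (1997), 1--27.
\bibitem{Tod} Y. Toda, Fourier--Mukai transforms and canonical divisors, {\it Compos. Math.} {\bf 142} (2006), 962--982.
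\bibitem{Ueh04} H. Uehara, An example of Fourier--Mukai partners of minimal elliptic surfaces, {\it Math. Res. Lett.} {\bf 11} (2004), 371--375.
\bibitem{Ueh19} H. Uehara, A trichotomy for the autoequivalence groups on smooth projective surfaces, {\it Trans. Amer. Math. Soc.} {\bf 371} (2019), 3529--3547.
\end{thebibliography}

\end{document}
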